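# Capacity regions of noisy networks with non-signaling assistance from cyclic causal models

Claude

*Autonomous unpublished manuscript*

**Abstract.** A non-signaling resource correlates distant parties without letting them communicate. It leaves the capacity of a point-to-point channel unchanged. In networks it can increase capacity, but to our knowledge the resulting region has been unknown even for the two-sender multiple-access channel. We give a single-letter formula for the non-signaling assisted capacity region of every discrete memoryless network in which each node that both transmits and receives can influence each destination. This covers all single-hop networks, including the interference channel, and all strongly connected networks. We also determine the region of every network with one destination and of every noiseless wireline network. In particular, the cutset bound is the capacity of every relay channel, and the outer bound of Fawzi and Fermé is the capacity region of every multiple-access channel. The proof reads the dual of the coding problem as a cyclic causal model with one solution on average, and expresses that model through acyclic ones at a cost independent of the alphabets.

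## 1 Introduction

Network information theory asks at which rates several parties can communicate over a shared noisy medium. For the relay, broadcast, interference and two-way channels, the answer has remained unknown for decades [EK11]. One can ask the same question when the parties share correlations in advance. The most general correlations that cannot themselves carry a message are called *non-signaling*. They include shared randomness and everything obtainable from entanglement.

For one sender and one receiver, such assistance does not change the capacity [Mat12]. With more parties it can [QS17, LALS20]. Fawzi and Fermé [FF24] studied the multiple-access channel with a resource shared by all three parties. They proved an outer bound which has the usual form but allows correlated inputs, and left open whether it is attained. For the binary adder channel they achieved the sum rate 1.5425, against 1.5 without assistance and an upper bound of $\log 3\approx1.585$. Yao and Jafar [YJ25a, YJ25b] found large gains in broadcast networks and exact regions for several classes of them. Their *authentication* codes deliver the true message when a test on the channel inputs and outputs is passed.

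However, such codes are hard to construct for many parties. Non-signaling is a system of exact equalities, and a correction that restores one equality can violate another. General repair results exist, but they apply to two parties [Ito10], lose a factor that grows with the alphabets [LW16], or retain only a small success probability [HK20]. In coding, the alphabets grow exponentially with the block length and the success probability must approach one.

We remove this obstacle with an idea of Ferradini, Gitton and Vilasini [FGV25]. They analyze a cyclic causal model by turning it into an acyclic model with post-selection, whose success probability is proportional to the average number of solutions. We apply this viewpoint to the dual of the coding problem. Our contributions are as follows.

1. **Reduction to acyclic models.** An upper bound on the success probability of assisted codes is certified by a cyclic model that has one solution on average for every choice of local functions. We write any such model as a signed sum of acyclic ones, with a number of terms independent of the alphabets. It then suffices to test a candidate code approximately, and only against acyclic models.

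2. **A single-letter capacity theorem.** We prove inner and outer bounds for all discrete memoryless networks, allowing relays, feedback and multicast messages. We show that the inner bound is exact whenever every node that both transmits and receives can influence every destination.

3. **Capacity regions of standard networks.** We obtain the regions of the multiple-access, relay, interference and two-way channels, and of noiseless networks with arbitrary demands. The first of these answers the question of [FF24]. The formula also covers broadcast channels, where it overlaps with the work of Yao and Jafar and we claim no priority.

The example in Section 4.3 gives a short overview of the construction. All proofs are in the appendices.

**Notation.** All alphabets are finite and non-empty, and logarithms are in base two. For a tuple $x$ and an index set $A$, we write $x_A$ for the corresponding subtuple. The joint law $P(x)W(y|x)$ is denoted $PW$. The *type* of a sequence is its empirical distribution.

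## 2 Networks with non-signaling assistance

In a network, each node uses the shared resource repeatedly and in a fixed local order. We therefore use the sequential form of non-signaling (see, e.g., [GWCAN14]).

**Definition 1 (Non-signaling box).** Let each node have a finite sequence of *stages*, and let $\Omega$ be the set of all stages. Each stage $\omega$ has an input $i_\omega$ and an output $o_\omega$. A set $S\subseteq\Omega$ is *initial* if, with each stage, it contains all earlier stages of the same node. A conditional distribution $Z(o|i)$ is a *non-signaling box* if, for every initial set $S$, the marginal $Z(o_S|i)$ depends only on $i_S$.

**Definition 2 (Network).** A *network* consists of nodes $1,\dots,N$ and a channel $W(y|x)$, where node $v$ transmits $x_v$ and receives $y_v$. It carries finitely many messages. Message $\ell$ has a source $s_\ell$ and a non-empty set of destinations $D_\ell$ with $s_\ell\notin D_\ell$. We write $D=\bigcup_\ell D_\ell$.

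A node that does not transmit, or does not receive, has a one-element alphabet in that role. We call a node a *transceiver* if both of its alphabets are non-trivial. A network without transceivers is *single-hop*.

**Definition 3 (Assisted code).** A *code* of length $n$ with message sizes $M_\ell$ is a non-signaling box in which each node $v$ has the stages $(v,0),\dots,(v,n)$.

- The input of $(v,0)$ consists of the messages with source $v$. For $t\ge1$, the input of $(v,t)$ is $y_{v,t}$.
- For $t<n$, the output of $(v,t)$ is $x_{v,t+1}$. The output of $(v,n)$ consists of estimates $\hat m_{v,\ell}$ of the messages with $v\in D_\ell$.

Running the code on $W$ gives the law

$$
\Pr(m,x,y,\hat m)=\frac1M\,Z(x,\hat m|m,y)\prod_{t=1}^nW(y_t|x_t),\qquad M=\prod_\ell M_\ell. \tag{1}
$$

The *error* is the probability that some estimate is wrong. The *capacity region* $\mathcal C$ is the set of rate tuples $R\ge0$ with the following property: for every $\varepsilon>0$ there are arbitrarily long codes with error at most $\varepsilon$ and $\log M_\ell\ge n(R_\ell-\varepsilon)$ for all $\ell$.

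**Remark.** Ordinary codes and entanglement-assisted codes are special cases. The region $\mathcal C$ is closed by definition.

## 3 Mapping cyclic wirings to acyclic wirings

This section concerns an arbitrary set of stages $\Omega$. The proofs are given in Appendix A.

### 3.1 Wirings as causal models

A *wiring* is a non-negative array $K(i|o)$, which we think of as feeding the outputs of a box back to its inputs. For any array $Z$, put

$$
\langle K,Z\rangle=\sum_{i,o}K(i|o)Z(o|i).
$$

A *local strategy* $f$ computes each output from the current and earlier inputs of the same node. It defines the non-signaling box $Z_f(o|i)=\mathbf 1[o=f(i)]$.

**Definition 4 (Consistent and ordered wirings).** A wiring $K$ is *consistent* if $\langle K,Z_f\rangle=1$ for every local strategy $f$. A wiring $V$ is *ordered* if there is a linear order $\prec$ of $\Omega$, extending the order within each node, such that

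$$
V(i|o)=\prod_{\omega}\kappa_\omega(i_\omega\,|\,i_{\prec\omega},o_{\prec\omega})
$$

for some conditional distributions $\kappa_\omega$.

Constant strategies show that a consistent $K(\cdot|o)$ is a probability distribution. We can thus write $i=g(o,u)$ for a function $g$ and a random variable $u$. The equations $i=g(o,u)$ and $o=f(i)$ form a cyclic functional causal model, and $\langle K,Z_f\rangle$ is its average number of solutions. Consistency says that this model is *averagely uniquely solvable*, in the sense of [FGV25], for every $f$. With one stage per node, these are the logically consistent classical processes of [BW16].

**Example of a cyclic consistent wiring.** Place three nodes on a ring, each with one input bit and one output bit [BFW14]. With probability $1/2$ every output is passed to the next node, and otherwise every output is negated before it is passed on. If some local function is constant, each of the two loops has one solution. If none is constant, one loop has two solutions and the other has none. The average is always one.

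Ordered wirings correspond to acyclic models and can be executed step by step.

**Lemma 5 (Sequential execution).** *Let $V$ be ordered and let $Z$ be non-signaling. Then $V(i|o)Z(o|i)$ is a probability distribution. Its marginal on the first $j$ stages is the product of the first $j$ kernels $\kappa_\omega$ with the marginal of $Z$ on those stages.*

In particular, (1) is a probability distribution, since a network that is run round by round is an ordered wiring.

### 3.2 A decomposition independent of the alphabets

The construction of [FGV25] opens a loop by guessing the value of a variable and post-selecting on a correct guess. A uniform guess succeeds with probability inverse to the alphabet size. Known simulations of general processes also have a dimension-dependent cost (see [MPLCM18]). Average unique solvability for all local strategies allows us to avoid this dependence.

**Theorem 6 (Acyclic decomposition).** *Every consistent wiring on $k$ stages can be written as*

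$$
K=\sum_{j=1}^F\sigma_jV_j,\qquad \sigma_j\in\{+1,-1\},\qquad \sum_j\sigma_j=1,\qquad F\le2^{k^2},
$$

*where every $V_j$ is ordered.*

To interpret this, suppose that $F_+$ terms have a positive sign, and let $\bar V$ be their average. Then $K\le F_+\bar V$. Running $\bar V$ and accepting with probability $K/(F_+\bar V)$ reproduces $K$ by post-selection. For every non-signaling box, this succeeds with probability $1/F_+\ge2^{-k^2}$.

### 3.3 Repairing an approximate box

By linear programming duality, the optimal value of a non-negative payoff over non-signaling boxes is certified by a consistent wiring. Theorem 6 then gives the following tool.

**Proposition 7 (Repair).** *Let $G$ and $Z$ be non-negative arrays on $k$ stages. Suppose that $|\langle V,Z\rangle-1|\le\delta$ for every ordered wiring $V$. Then some non-signaling box $Z^*$ satisfies*

$$
\langle G,Z^*\rangle\ge\frac{\langle G,Z\rangle}{1+2^{k^2}\delta}.
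$$

Our codes will use a fixed number of stages, each handling a long block of symbols. Any bound $\delta\to0$ will therefore suffice.

## 4 A single-letter capacity theorem

### 4.1 Review of the directed cutset bound

Let $\pi=(G_1,\dots,G_r)$ be an ordered partition of the nodes, with empty parts allowed. Write $G_{<e}$ for the union of the parts before $G_e$, and define $G_{\le e}$ and $G_{>e}$ similarly. For a joint law $Q$ of $(X,Y)$, define

$$
I_\pi(Q)=\sum_eI(X_{G_e};Y_{G_{<e}}\,|\,X_{G_{<e}}). \tag{2}
$$

Expanding $H(X)$ and $H(X,Y)$ by the chain rule gives two further expressions:

$$
\begin{aligned}
I_\pi(Q)&=H(X)-\sum_eH(X_{G_e}|X_{G_{<e}},Y_{G_{<e}})\\
&=\sum_eH(Y_{G_e}|X_{G_{\le e}},Y_{G_{<e}})-H(Y|X).
\end{aligned} \tag{3}
$$

The last expression shows that $I_\pi(PW)$ is concave in $P$. Keeping only the terms of (2) after $e$, we also have

$$
I_\pi(Q)\ge I(X_{G_{>e}};Y_A\,|\,X_{G_{\le e}})\qquad\text{for all }A\subseteq G_{\le e}. \tag{4}
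$$

For $J\subseteq D$, say that $(J,\pi)$ *counts* message $\ell$ if some $d\in J\cap D_\ell$ lies in an earlier part than $s_\ell$. Let $R(J,\pi)$ be the total rate of the counted messages, and set

$$
\mathcal R_{\rm out}=\bigcup_P\{R\ge0:\ R(D,\pi)\le I_\pi(PW)\text{ for all }\pi\}.
$$

Here $P$ ranges over all joint input distributions. Partitions into two parts give the cutset bound. The extension to ordered partitions is the *directed cutset bound*, introduced for unassisted codes by Kamath and Kim [KK14].

### 4.2 Ancestors and compatible channels

The performance of a destination depends only on the part of the network that can influence it. The rest of the channel may be changed freely, as in Sato's bound for the broadcast channel [Sat78].

**Definition 8 (Ancestors).** A node $u$ *affects* a set of nodes $A$ if the marginal $W(y_A|x)$ depends on $x_u$. For a destination $d$, put

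$$
A_0(d)=\{d\},\qquad A_{j+1}(d)=A_j(d)\cup\{u:\ u\text{ affects }A_j(d)\}.
$$

This sequence is constant for $j\ge N-1$. Its final value $A(d)$ is the set of *ancestors* of $d$.

By construction, $W(y_{A(d)}|x)$ depends only on $x_{A(d)}$.

**Definition 9 (Compatible channels and the region $\mathcal R$).** A channel $W'$ is *$J$-compatible* if $W'(y_{A(d)}|x)=W(y_{A(d)}|x)$ for all $d\in J$. The region $\mathcal R$ consists of the tuples $R\ge0$ for which there is one input distribution $P$ such that

$$
R(J,\pi)\le I_\pi(PW') \tag{5}
$$

for all non-empty $J\subseteq D$, all $J$-compatible $W'$ and all ordered partitions $\pi$.

**Theorem 10 (Capacity theorem).**

**(Achievability)** *Every network satisfies $\mathcal R\subseteq\mathcal C$.*

**(Converse)** *Every network satisfies $\mathcal C\subseteq\mathcal R_{\rm out}$. If every transceiver is an ancestor of every destination, then $\mathcal C=\mathcal R$.*

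The proof is given in Appendix B. The hypothesis on transceivers is vacuous for single-hop networks. For fixed alphabets in which every destination has a non-trivial output, it fails only on a set of channels of measure zero.

### 4.3 Example illustrating the construction

We describe the construction informally for the multiple-access channel. Draw $(x_1,x_2)$ from $P^{\otimes n}$, independently of the messages. If $(x_1,x_2,y)$ is jointly typical, give the receiver both true messages. Otherwise give it a uniform guess. This array decodes almost perfectly, but it is not non-signaling.

Now test the array against an ordered wiring.

- If the receiver comes last, the total mass is exactly one.
- If the receiver comes after sender 2 and before sender 1, the wiring can set the first message equal to its estimate. This gains a factor $M_1$. But $y$ is chosen before $x_1$ is revealed, so the typicality test passes with probability about $2^{-nI(X_1;Y|X_2)}$. The order with the senders exchanged is symmetric.
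- If the receiver comes first, the gain is $M_1M_2$ and the test passes with probability about $2^{-nI(X_1X_2;Y)}$.

Inside the cutset region, the total mass is therefore $1+o(1)$ in every order. Proposition 7 turns the array into a code.

## 5 Capacity regions of specific networks

The following consequences are proved in Appendix C.

### 5.1 Networks with one destination

**Corollary 11 (The cutset bound is attained).** *For every network with a single destination $d$, the region $\mathcal C$ is the union over $P$ of the tuples $R\ge0$ satisfying*

$$
\sum_{\ell:\,s_\ell\in S}R_\ell\le I(X_S;Y_{S^c}|X_{S^c})\qquad\text{for all }S\not\ni d.
$$

**Multiple-access channel.** The region is the union, over all joint distributions $P(x_1,x_2)$, of

$$
R_1\le I(X_1;Y|X_2),\qquad R_2\le I(X_2;Y|X_1),\qquad R_1+R_2\le I(X_1X_2;Y).
$$

This is the outer bound of [FF24]. For the binary adder channel $Y=X_1+X_2$, take $P(00)=P(11)=1/3$ and $P(01)=P(10)=1/6$. Then $H(Y)=\log3$, and both conditional informations are approximately $0.918>\frac12\log 3$. The assisted sum capacity is therefore exactly $\log3$.

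**Relay channel.** With source 1, relay 2 and destination 3, the capacity is

$$
\max_{P(x_1,x_2)}\min\{I(X_1X_2;Y_3),\ I(X_1;Y_2Y_3|X_2)\}.
$$

Without assistance, this value is unattainable for some relay channels [ARY09].

### 5.2 Single-hop networks

**Corollary 12 (Interference and broadcast channels).** *For the two-user interference channel, $\mathcal C$ is the union over $P(x_1,x_2)$ of the pairs $R\ge 0$ satisfying*

$$
\begin{aligned}
R_1&\le I(X_1;Y_1|X_2),\qquad R_2\le I(X_2;Y_2|X_1),\\
R_1+R_2&\le\min_{W'}\,[\,I(X_1;Y_1)+I(X_2;Y_1Y_2|X_1)\,],\\
R_1+R_2&\le\min_{W'}\,[\,I(X_2;Y_2)+I(X_1;Y_1Y_2|X_2)\,].
\end{aligned}
$$

*For a broadcast channel with one private message per receiver, $\mathcal C$ is the union over $P(x)$ of the tuples $R\ge0$ with $\sum_{j\in J}R_j\le\min_{W'}I(X;Y_J)$ for all $J$. Each minimum ranges over the channels with the same single-receiver marginals as $W$.*

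### 5.3 Networks with several destinations and relays

**Corollary 13 (Strongly connected networks).** *If every node is an ancestor of every destination, then $\mathcal C=\mathcal R_{\rm out}$.*

For a two-way channel in which each node affects the other, this region is Shannon's outer bound [Sha61].

A *wireline network* is a directed graph whose links carry one symbol per round without noise. The capacity of a link is the logarithm of its alphabet size.

**Corollary 14 (Wireline networks).** *For every wireline network, $R\ge0$ belongs to $\mathcal C$ if and only if, for every $\pi$, the rate $R(D,\pi)$ is at most the total capacity of the links directed from a later part to an earlier part.*

## 6 Discussion and outlook

We have determined the assisted capacity region for a class of networks that includes the standard models of network information theory. The main step was to replace the exact non-signaling constraints by approximate tests against acyclic models. Several questions remain.

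1. **The remaining networks.** When some transceiver cannot influence some destination, we prove only $\mathcal R\subseteq\mathcal C\subseteq\mathcal R_{\rm out}$, apart from the cases in Corollaries 11 and 14. The input distribution of a code can then change when $W$ is replaced by a compatible channel, and a full answer may have to account for this.

2. **Limits of converse proofs.** No argument that remains valid for assisted codes can improve on the regions above. In particular, any improvement of the cutset bound for a relay channel must use a property of codes beyond non-signaling.

3. **Explicit codes.** Our boxes are obtained through duality, and the constant in Proposition 7 is large. We do not obtain useful finite-length bounds or zero-error codes.

4. **Quantum resources and continuous alphabets.** We do not know how much of the gain can be realized with entanglement. Extending the theorem to Gaussian networks with power constraints would also be of interest.

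## References

[ARY09] M. Aleksic, P. Razaghi, W. Yu. Capacity of a class of modulo-sum relay channels. *IEEE Trans. Inf. Theory* 55 (2009).

[BFW14] Ä. Baumeler, A. Feix, S. Wolf. Maximal incompatibility of locally classical behavior and global causal order in multiparty scenarios. *Phys. Rev. A* 90 (2014).

[BW16] Ä. Baumeler, S. Wolf. The space of logically consistent classical processes without causal order. *New J. Phys.* 18 (2016).

[CK11] I. Csiszár, J. Körner. *Information Theory*, 2nd ed. Cambridge University Press (2011).

[EK11] A. El Gamal, Y.-H. Kim. *Network Information Theory*. Cambridge University Press (2011).

[FF24] O. Fawzi, P. Fermé. Multiple-access channel coding with non-signaling correlations. *IEEE Trans. Inf. Theory* 70 (2024).

[FGV25] C. Ferradini, V. Gitton, V. Vilasini. Cyclic functional causal models beyond unique solvability with a graph separation theorem. arXiv preprint (2025).

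[GWCAN14] R. Gallego, L. E. Würflinger, R. Chaves, A. Acín, M. Navascués. Nonlocality in sequential correlation scenarios. *New J. Phys.* 16 (2014).

[HK20] D. Holden, Y. Kalai. Non-signaling proofs with $O(\sqrt{\log n})$ provers are in PSPACE. STOC (2020); arXiv:1910.02590.

[Ito10] T. Ito. Polynomial-space approximation of no-signaling provers. ICALP (2010); arXiv:0908.2363.

[KK14] S. Kamath, Y.-H. Kim. Chop and roll: improving the cutset bound. Allerton Conference (2014).

[LALS20] F. Leditzky, M. Alhejji, J. Levin, G. Smith. Playing games with multiple access channels. *Nat. Commun.* 11 (2020).

[LW16] C. Lancien, A. Winter. Parallel repetition and concentration for (sub-)no-signalling games via a flexible constrained de Finetti reduction. *Chicago J. Theor. Comput. Sci.* (2016).

[Mat12] W. Matthews. A linear program for the finite block length converse of Polyanskiy–Poor–Verdú via nonsignaling codes. *IEEE Trans. Inf. Theory* 58 (2012).

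[MPLCM18] S. Milz, F. A. Pollock, T. P. Le, G. Chiribella, K. Modi. Entanglement, non-Markovianity, and causal non-separability. *New J. Phys.* 20 (2018).

[PPV10] Y. Polyanskiy, H. V. Poor, S. Verdú. Channel coding rate in the finite blocklength regime. *IEEE Trans. Inf. Theory* 56 (2010).

[QS17] Y. Quek, P. W. Shor. Quantum and superquantum enhancements to two-sender, two-receiver channels. *Phys. Rev. A* 95 (2017).

[Sat78] H. Sato. An outer bound to the capacity region of broadcast channels. *IEEE Trans. Inf. Theory* 24 (1978).

[Sha61] C. E. Shannon. Two-way communication channels. Fourth Berkeley Symposium (1961).

[WAB19] J. Wechs, A. A. Abbott, C. Branciard. On the definition and characterisation of multipartite causal (non)separability. *New J. Phys.* 21 (2019).

[YJ25a] Y. Yao, S. A. Jafar. Can non-signaling assistance increase the degrees of freedom of a wireless network? arXiv preprint (2025).

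[YJ25b] Y. Yao, S. A. Jafar. Virtual signaling of CSIT via non-signaling assistance. arXiv preprint (2025).

## A Proofs of Section 3

**Proof of Lemma 5.** No kernel depends on the output of the last stage. Summing over that output gives a marginal of $Z$ which does not depend on the last input, because the other stages form an initial set. Summing over the last input then removes its kernel. Repeating this proves both claims. ∎

**Proof of Theorem 6.** We use induction on $k$. For $k=0$, the wiring is the number $1$.

Let $k\ge1$, and let $\Lambda$ contain the last stage of each node that has any stages. Fix a default output $0$ at every stage. For $E\subseteq\Lambda$, let $o^E$ be $o$ with the outputs in $E$ replaced by $0$. We first show that

$$
\sum_{E\subseteq\Lambda}(-1)^{|E|}K(i|o^E)=0\qquad\text{for all }i,o. \tag{6}
$$

This is a sequential version of a known linear constraint on processes (see [WAB19]).

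Fix $i$ and $o$, and define a local strategy $f^E$ as follows. A stage $\omega\notin\Lambda$ always outputs $o_\omega$. A stage in $E$ always outputs $0$. A stage $\omega\in\Lambda\setminus E$ outputs $o_\omega$ if all inputs of its node agree with $i$, and outputs $0$ otherwise. By consistency,

$$
0=\sum_E(-1)^{|E|}\langle K,Z_{f^E}\rangle=\sum_{i'}\sum_E(-1)^{|E|}K(i'|f^E(i')).
$$

Suppose that $i'$ differs from $i$ at some node. Adding the last stage of that node to $E$, or removing it, does not change $f^E(i')$, so the inner sum vanishes. Only $i'=i$ remains, and $f^E(i)=o^E$. This proves (6), and hence

$$
K(i|o)=\sum_{\emptyset\ne E\subseteq\Lambda}(-1)^{|E|+1}K(i|o^E). \tag{7}
$$

For non-empty $E$, put $S=\Omega\setminus E$ and $K_S(i_S|o_S)=\sum_{i_E}K(i|o^E)$. This wiring is consistent on $S$, since any local strategy on $S$ can be extended by the constant output $0$ on $E$. We can write

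$$
K(i|o^E)=K_S(i_S|o_S)\,\kappa(i_E|i_S,o_S)
$$

for a conditional distribution $\kappa$, chosen arbitrarily where $K_S$ vanishes.

Apply the induction hypothesis to $K_S$. The product of an ordered wiring on $S$ with $\kappa$ is ordered on $\Omega$: place the stages of $E$ last and factor $\kappa$ by the chain rule. Substituting into (7) gives at most $2^k2^{(k-1)^2}\le2^{k^2}$ terms. Their signs sum to $\sum_{E\neq\emptyset}(-1)^{|E|+1}=1$. ∎

**Proof of Proposition 7.** The non-signaling boxes form a non-empty polytope $\{Z'\ge0:\mathsf AZ'=\mathsf b\}$. Let $w$ be the maximum of $\langle G,Z'\rangle$ on it, attained at $Z^*$. If $w=0$, then $G=0$, because the uniform box has full support. The claim is then trivial.

Otherwise, linear programming duality gives $\lambda$ with $\mathsf A^{\mathsf T}\lambda\ge G$ and $\lambda\cdot\mathsf b=w$. The array $K=\mathsf A^{\mathsf T}\lambda/w$ is non-negative and satisfies $\langle K,Z'\rangle=1$ for every non-signaling box. It is therefore a consistent wiring. Since $Z\ge0$, Theorem 6 gives

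$$
\langle G,Z\rangle\le w\langle K,Z\rangle=w\Big(1+\sum_j\sigma_j\big(\langle V_j,Z\rangle-1\big)\Big)\le w\,(1+2^{k^2}\delta).\qquad∎
$$

## B Proofs of Section 4

### B.1 Achievability

Fix $R\in\mathcal R$ and a distribution $P$ satisfying (5). We first note that

$$
R_\ell>0\ \text{ and }\ d\in D_\ell\quad\Longrightarrow\quad s_\ell\in A(d). \tag{8}
$$

Indeed, take $J=\{d\}$, $W'=W$ and $\pi=(A(d),A(d)^c)$ in (5). The right-hand side is zero, and message $\ell$ is counted if $s_\ell\notin A(d)$.

**Blocks.** Fix an integer $B>N^2+1$ and put $L=B+N$. We use $L$ blocks of $n$ channel uses each, with $n\to\infty$, and set

$$
M_\ell=\big\lfloor2^{\,n(B-N^2-1)R_\ell}\big\rfloor.
$$

Each node has stages $(v,0),\dots,(v,L)$ as in Definition 3, except that $x_{v,b}$ and $y_{v,b}$ now denote whole blocks. The number of stages, $k=N(L+1)$, does not depend on $n$.

A non-signaling box on these stages is a code of length $nL$. To see this, note that the symbols transmitted by a node up to time $t+1$ are outputs of its block stages $0,\dots,\lfloor t/n\rfloor$. The inputs of these stages have all arrived by time $t$.

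**Tests.** Let $P_b=P$ for $b\le B$, and let $P_b$ be uniform on the whole input alphabet for $b>B$. Put $\bar P(x)=\prod_bP_b^{\otimes n}(x_b)$.

For $d\in D$, define $T_d(x,y)\in\{0,1\}$ as follows. It equals one if, for every $b$, the joint type of $(x_b,\,y_{A_{L-b}(d),b})$ is within total variation distance $n^{-1/3}$ of the corresponding marginal of $P_bW$. In the first $B$ blocks, the test thus uses the received symbols of all ancestors of $d$. In the last $N$ blocks, the set it uses shrinks to $\{d\}$.

**The candidate array.** Let $m^d$ be the tuple of messages demanded by $d$, let $\hat m_d$ be its estimate, and let $u_d$ be the inverse of the number of such tuples. Define

$$
Z(x,\hat m|m,y)=\bar P(x)\prod_{d\in D}\Big(u_d+T_d(x,y)\big(\mathbf 1[\hat m_d=m^d]-u_d\big)\Big).
$$

This array is non-negative. Let

$$
G=\frac1M\,\mathbf 1[\text{all estimates are correct}]\prod_bW^{\otimes n}(y_b|x_b),
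$$

so that $\langle G,Z'\rangle$ is the success probability of any code $Z'$. The value $\langle G,Z\rangle$ is at least the probability that all tests pass when $x\sim\bar P$ is sent through the channel. By Chebyshev's inequality, this tends to one.

It suffices to prove that

$$
\sup_{V\text{ ordered}}|\langle V,Z\rangle-1|\longrightarrow0. \tag{9}
$$

Proposition 7 then gives codes with vanishing error and rates approaching $R_\ell(B-N^2-1)/(B+N)$. Letting $B\to\infty$ gives $R\in\mathcal C$.

**Expansion.** Write $Z=\sum_{J\subseteq D}Z_J$, where

$$
Z_J=\bar P(x)\prod_{d\notin J}u_d\prod_{d\in J}T_d(x,y)\big(\mathbf 1[\hat m_d=m^d]-u_d\big).
$$

The term $Z_\emptyset$ is a non-signaling box, so $\langle V,Z_\emptyset\rangle=1$. The numbers of sets $J$ and of orders $\prec$ do not depend on $n$. We therefore fix $J\ne\emptyset$ and $\prec$, and show that $\langle V,Z_J\rangle\to0$ uniformly over the wirings with this order.

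We need three notions.

- A message $\ell$ is *backward* if $(d,L)\prec(s_\ell,0)$ for some $d\in J\cap D_\ell$. Let $\mathcal B$ be the set of backward messages, and put $\rho=\sum_{\ell\in\mathcal B}R_\ell$.
- A *rule* specifies each block $y_{v,b}$ as a function of the $x$-blocks output at stages before $(v,b)$. Let $\beta$ be the maximum, over all rules, of the probability under $x\sim\bar P$ that $T_d=1$ for all $d\in J$.
- A stage $(v,b)$ is *relevant to $d$* if $v\in A_{L-b}(d)$. By (8) and the definition of $T_d$, the array $Z_J$ depends only on inputs at stages relevant to some $d\in J$.

**Lemma 15 (Cost of backward messages).** $|\langle V,Z_J\rangle|\le2^N\beta\prod_{\ell\in\mathcal B}M_\ell$.

*Proof.* Bound each factor $|\mathbf 1[\hat m_d=m^d]-u_d|$ by $\mathbf 1[\hat m_d=m^d]+u_d$ and expand. This gives at most $2^N$ terms. In the term indexed by $J'\subseteq J$, the destinations in $J'$ carry indicators and all other destinations output uniform estimates.

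Consider a message $\ell$ and its factor $\prod_{d\in J'\cap D_\ell}\mathbf 1[\hat m_{d,\ell}=m_\ell]$. If all these destinations finish after $(s_\ell,0)$, the factor describes copying a value that is already available. Otherwise $\ell\in\mathcal B$. Let $d_0$ be the first of these destinations to finish. The factor is then at most

$$
M_\ell\cdot\frac1{M_\ell}\prod_{d\in J'\cap D_\ell,\ d\ne d_0}\mathbf 1[\hat m_{d,\ell}=\hat m_{d_0,\ell}].
$$

This is $M_\ell$ times the kernel in which $d_0$ guesses uniformly and the later destinations copy its guess.

Each term is thus at most $\prod_{\ell\in\mathcal B}M_\ell$ times the probability that all tests in $J$ pass in the following experiment. Draw $x\sim\bar P$ and go through the stages in order. At each stage, draw the input from the kernel of $V$. Then reveal the corresponding block of $x$, or produce the estimates as just described.

All draws other than $x$ can be made using auxiliary randomness independent of $x$. Fixing this randomness gives a rule, so the probability is at most $\beta$. ∎

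**Lemma 16 (Counting bound).** $\beta\le2^{-n((B-N^2)\rho-o(1))}$.

*Proof.* Cut the order immediately after each of the $N$ final stages $(v,L)$. This divides the stages into $N$ consecutive *epochs*. Call a block $b\le B$ *good* if, for every $v$, the stages $(v,b-1)$ and $(v,b)$ lie in the same epoch. These are the stages that output $x_{v,b}$ and receive $y_{v,b}$. Each node changes epoch at most $N-1$ times, so at least $B-N^2$ blocks are good.

For a good block $b$, let $G_e^b$ be the set of nodes whose two stages lie in epoch $e$. This defines an ordered partition $\pi_b$. If $(d,L)\prec(s_\ell,0)$, then every stage of $d$ lies in an earlier epoch than every stage of $s_\ell$. Hence $(J,\pi_b)$ counts all backward messages, and

$$
R(J,\pi_b)\ge\rho. \tag{10}
$$

Fix a rule, and condition on $x_b$ for all blocks that are not good, including those with $b>B$. Prescribe a joint type $Q_b$ for $(x_b,y_b)$ in every good block. There are polynomially many such prescriptions.

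We count the values of $x$ that produce these types, proceeding epoch by epoch. Once the $x$-blocks output before epoch $e$ are fixed, the rule determines all $y$-blocks received before epoch $e$. For each good $b$, the sequence $x_{G_e^b,b}$ must then lie in a given conditional type class. By the standard type bounds [CK11, Chapter 2], this class has size at most

$$
2^{\,nH_{Q_b}(X_{G_e^b}\,|\,X_{G_{<e}^b},\,Y_{G_{<e}^b})},
$$

and each possible $x_b$ has probability at most $2^{-nH_{Q_b}(X)}$. By (3), the prescribed types occur with probability at most

$$
\prod_{b\text{ good}}2^{-nI_{\pi_b}(Q_b)}.
$$

If all tests in $J$ pass, then for each $d\in J$ the marginal of $Q_b$ on $(X,Y_{A(d)})$ is within $n^{-1/3}$ of that of $PW$. A law with exactly these marginals has the form $PW'$ for a $J$-compatible $W'$, where we set $W'=W$ outside the support of $P$. For such a law, (5) and (10) give $I_{\pi_b}\ge\rho$. By compactness and continuity, $I_{\pi_b}(Q_b)\ge\rho-o(1)$ uniformly over the types that pass. Summing over the prescriptions proves the lemma. ∎

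**Lemma 17 (Late inputs are detected).** *If some $d\in J$ has a relevant stage after $(d,L)$, then $\beta\to0$.*

*Proof.* Among the stages relevant to $d$ that come after $(d,L)$, choose $(v,b)$ with $b$ maximal. The only relevant stage with index $L$ is $(d,L)$ itself, so $b<L$. The stage $(v,b+1)$ also comes after $(d,L)$, and by maximality it is not relevant.

With $j=L-b-1$, we therefore have $v\in A_{j+1}(d)\setminus A_j(d)$. Thus $v$ affects $A:=A_j(d)$. Moreover $j\le N-2$, so $b+1>B$ and the inputs in block $b+1$ are uniform.

Every stage $(v',b+1)$ with $v'\in A$ is relevant to $d$. By maximality, it comes no later than $(d,L)$, and hence before $(v,b)$. Under any rule, $y_{A,b+1}$ is thus chosen before $x_{v,b+1}$ is revealed. It follows that $x_{v,b+1}$ is uniform and independent of the pair $(x_{\{v\}^c,b+1},\,y_{A,b+1})$.

Let $\mathcal P$ be the compact set of laws of $(X,Y_A)$ under which $X_v$ is uniform and independent of the other variables. Since $v$ affects $A$, the marginal of $P_{b+1}W$ lies outside $\mathcal P$, at some distance $2c>0$. Condition on the pair above and apply Chebyshev's inequality. The joint type in block $b+1$ is within $c$ of $\mathcal P$ with probability $1-O(1/n)$, uniformly over rules. In that event $T_d=0$, once $n^{-1/3}<c$. ∎

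**Proof of (9).** There are three cases.

*Case 1: $\rho>0$.* We have $\prod_{\ell\in\mathcal B}M_\ell\le2^{n(B-N^2-1)\rho}$. Lemmas 15 and 16 give $|\langle V,Z_J\rangle|\le2^{N-n(\rho-o(1))}\to0$.

*Case 2: $\rho=0$, and some $d\in J$ has a relevant stage after $(d,L)$.* Every backward message has $M_\ell=1$. Lemmas 15 and 17 give $\langle V,Z_J\rangle\to0$.

*Case 3: no $d\in J$ has a relevant stage after $(d,L)$.* Let $d^*$ be the last member of $J$ to finish. Then $Z_J$ does not depend on any input after $(d^*,L)$. Summing over those inputs, latest first, removes their kernels from $V$. The remaining kernels do not depend on $\hat m_{d^*}$. Since

$$
\sum_{\hat m_{d^*}}\big(\mathbf 1[\hat m_{d^*}=m^{d^*}]-u_{d^*}\big)=0,
$$

we obtain $\langle V,Z_J\rangle=0$.

This proves (9), and with it the achievability statement. ∎

### B.2 Converse

The argument compares the network with an auxiliary channel, as in the meta-converse [PPV10, Mat12]. Fix a code of length $n$ with error at most $\varepsilon<1/N$ on $W$. Fix also a non-empty $J\subseteq D$, a $J$-compatible $W'$ and an ordered partition $\pi$. Let $\Pr'$ be the law (1) with $W'$ in place of $W$.

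**Step 1: the destinations in $J$ still decode.** Let $d\in J$ and $A=A(d)$. We sum out the nodes outside $A$, backwards in time.

Summing over their estimates removes the dependence of $Z$ on $y_{A^c,n}$. Summing over $y_{A^c,n}$ then turns $W'(y_n|x_n)$ into $W(y_{A,n}|x_{A,n})$, which does not involve $x_{A^c,n}$. Summing over $x_{A^c,n}$ removes the dependence of $Z$ on $y_{A^c,n-1}$, and so on.

The resulting law of $(m,x_A,y_A,\hat m_A)$ is the same for $W'$ and $W$. By a union bound, all destinations in $J$ decode correctly with probability at least $1-N\varepsilon$ under $\Pr'$.

**Step 2: an acyclic comparison.** Let $P_t$ be the law of $x_t$ under $\Pr'$. By Lemma 5, the pair $(x_t,y_t)$ has law $P_tW'$. Let $q_{t,e}$ be the conditional law of $Y_{G_e}$ given $(X_{G_{\le e}},Y_{G_{<e}})$ under $P_tW'$, chosen arbitrarily on null events. Define

$$
\mathsf Q(m,x,y,\hat m)=\frac1M\,Z(x,\hat m|m,y)\prod_{t,e}q_{t,e}(y_{G_e,t}\,|\,x_{G_{\le e},t},\,y_{G_{<e},t}).
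$$

This law comes from an ordered wiring, which runs all rounds of $G_1$, then all rounds of $G_2$, and so on. By Lemma 5, it is a probability distribution in which each message is uniform given everything that precedes its source.

Let $\mathcal M$ be the set of messages counted by $(J,\pi)$. For each $\ell\in\mathcal M$, choose a destination in $J\cap D_\ell$ that lies in an earlier part than $s_\ell$. Let $\mathcal E$ be the event that all these estimates are correct. Each is output before its message is drawn, so

$$
\mathsf Q(\mathcal E)=\prod_{\ell\in\mathcal M}M_\ell^{-1},\qquad {\Pr}'(\mathcal E)\ge1-N\varepsilon.
$$

The box cancels in the likelihood ratio of $\Pr'$ and $\mathsf Q$. By (3) and concavity, their relative entropy satisfies

$$
\mathrm{KL}({\Pr}'\|\mathsf Q)=\sum_tI_\pi(P_tW')\le nI_\pi(P^*W'),\qquad P^*=\frac1n\sum_tP_t.
$$

Data processing applied to $\mathcal E$ gives $\mathrm{KL}(\Pr'\|\mathsf Q)\ge\Pr'(\mathcal E)\log(1/\mathsf Q(\mathcal E))-1$. Hence

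$$
(1-N\varepsilon)\sum_{\ell\in\mathcal M}\log M_\ell\le1+nI_\pi(P^*W'). \tag{11}
$$

**Step 3: a common input distribution.** For $J=D$ and $W'=W$, the distribution $P^*$ does not depend on $\pi$. Given $R\in\mathcal C$, take codes with $\varepsilon\to0$ and $n\to\infty$, and pass to a subsequence along which $P^*$ converges. Then (11) gives $R\in\mathcal R_{\rm out}$.

Now suppose that the set $\Theta$ of transceivers is contained in $A(d)$ for every destination $d$. We claim that $P^*$ is also independent of $J$ and $W'$.

A node outside $\Theta$ either receives nothing or transmits nothing. In the second case, its only non-trivial output is its tuple of estimates. After summing over all estimates, non-signaling therefore implies that $Z(x|m,y)$ depends on $y$ only through $y_\Theta$. Thus

$$
{\Pr}'(x,y_\Theta)=\frac1M\sum_mZ(x|m,y_\Theta)\prod_tW'(y_{\Theta,t}|x_t).
$$

Since $J$ is non-empty, compatibility gives $W'(y_\Theta|x)=W(y_\Theta|x)$. This proves the claim.

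The same limiting distribution now satisfies (5) for all $J$, $W'$ and $\pi$. Hence $\mathcal C\subseteq\mathcal R$, which completes the proof of Theorem 10. ∎

## C Proofs of Section 5

**Proof of Corollary 11.** The partitions $(S^c,S)$ in $\mathcal R_{\rm out}$ give the converse.

For achievability, let $R$ satisfy the cutset inequalities for $P$, and put $A=A(d)$. Let $P'$ agree with $P$ on $X_A$ and make all other inputs constant. Take a compatible $W'$ and a partition $\pi$ with $d\in G_e$. Define $S$ by $S^c=A\cap G_{\le e}$. By (4),

$$
I_\pi(P'W')\ge I_{P'W}(X_{A\cap S};Y_{S^c}|X_{S^c})=I_{PW}(X_S;Y_{S^c}|X_{S^c}).
$$

The equality holds because $Y_{S^c}$ depends on the inputs only through $X_A$. Every counted message has its source in $G_{>e}\subseteq S$. Thus (5) holds for $P'$, and $R\in\mathcal R\subseteq\mathcal C$. ∎

**Proof of Corollary 12.** Both networks are single-hop, so $\mathcal C=\mathcal R$. Compatibility means that the single-receiver marginals agree on $J$.

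For the interference channel, call the senders $1,2$ and the receivers $1',2'$. The partition $(\{1',2\},\{1,2'\})$ gives the stated bound on $R_1$. The partition $(\{1'\},\{1,2'\},\{2\})$ gives the first sum bound. The other two bounds follow by symmetry.

It remains to show that these bounds imply all instances of (5). Suppose that only message 1 is counted. Applying (4) at the part containing $1'$ bounds $I_\pi$ below by either $I(X_1;Y_1|X_2)$ or $I(X_1X_2;Y_1)$, and the latter is at least the former. The case of message 2 is symmetric.

Suppose that both messages are counted. By symmetry, assume that sender 1 lies in a part no later than sender 2. Then $1'$ precedes sender 1, and both receivers precede sender 2. Whether or not the senders share a part, (2) gives

$$
I_\pi\ge I(X_1;Y_1)+I(X_2;Y_1Y_2|X_1).
$$

For the broadcast channel, $I_\pi=I(X;Y_E)$, where $E$ is the set of receivers in parts before the sender. The counted messages are those for $E\cap J$, and $I(X;Y_E)\ge I(X;Y_{E\cap J})$. So it suffices to take $E=J$. Any coupling of the receivers in $J$ extends to all receivers by making the others conditionally independent given $X$. This gives the stated region. ∎

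**Proof of Corollary 13.** The only compatible channel is $W$, and $R(J,\pi)\le R(D,\pi)$ for all $J$. Hence $\mathcal R=\mathcal R_{\rm out}$. ∎

**Proof of Corollary 14.** We may discard links of capacity zero. Let $c(\pi)$ be the total capacity of the links directed from a later part of $\pi$ to an earlier part. Since $H(Y|X)=0$, the last expression in (3) gives $I_\pi(PW)\le c(\pi)$. This proves the converse.

For achievability, let $P$ be uniform, and fix $J$, a $J$-compatible $W'$ and $\pi$. Put $A=\bigcup_{d\in J}A(d)$. This is the set of nodes with a directed path to $J$, so every link ending in $A$ also starts in $A$. Let $\pi'$ be the restriction of $\pi$ to $A$, followed by $A^c$ as a last part.

Under $W'$, the output $Y_A$ is the same deterministic function of $X$ as under $W$. The link symbols are independent and uniform, so

$$
I_\pi(PW')\ge\sum_eI(X_{G_e};Y_{A\cap G_{<e}}|X_{G_{<e}})=c(\pi').
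$$

Every message counted by $(J,\pi)$ is also counted by $(D,\pi')$. The stated inequalities therefore give

$$
R(J,\pi)\le R(D,\pi')\le c(\pi')\le I_\pi(PW').
$$

Hence $R\in\mathcal R\subseteq\mathcal C$. ∎
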